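\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ts}{\otimes}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Existence of Hermitian-Einstein metrics with prescribed Chern classes}
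\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic converse to the Bogomolov--L\"ubke inequality on projective manifolds of any dimension $n$. A smooth complex vector bundle of rank $r\geq n(n-1)$ with algebraic $K$-theory class carries a stable holomorphic structure, and hence a Hermitian-Einstein metric, once its discriminant lies far enough inside an open cone and dominates the higher Chern classes. The constants do not depend on $r$. Consequently, in these ranks there is no homogeneous Chern number inequality for stable bundles beyond the classical one. On threefolds every rank $r\geq 3$ is allowed and the range of $c_3$ has the optimal order. This proves the Douglas--Reinbacher--Yau conjecture at large volume for all $r\geq3$. We also extend Taubes' existence theorem to projective manifolds of all dimensions, and show that every topological vector bundle of rank greater than $n$ on $\P^n$ is algebraic.
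\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chern number inequalities tell us which topological vector bundles cannot carry Hermitian-Einstein metrics. This paper is about those which can. The link with algebraic geometry is the theorem of Donaldson and Uhlenbeck--Yau \cite{Don85,UY86,Don87}, extended to Gauduchon metrics by Li--Yau \cite{LY86}.

\begin{thmA}
A slope stable holomorphic vector bundle over a compact K\"ahler or Gauduchon manifold $(M,\omega_g)$ admits a Hermitian-Einstein metric.
\end{thmA}

For a complex vector bundle $V$ of rank $r$ on an $n$-dimensional complex manifold we use the normalized Chern character
\begin{equation}
\kappa(V)=\ch(V)\,e^{-c_1(V)/r}=r+\kappa_2+\cdots+\kappa_n .
\end{equation}
It is unchanged when $V$ is twisted by a line bundle, and $2r\kappa_2=(r-1)c_1^2-2rc_2$. By solving a twisted Hermitian-Einstein equation, Wang, Yang and Yau \cite[Theorem~1.6]{WYY26} recently showed that every holomorphic bundle $E$ on a compact K\"ahler manifold satisfies
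\begin{equation}\label{WYY}
2r\int_M\kappa_2(E)\wedge\omega_g^{n-2}\leq\Bigl\lfloor\frac{r^2}{4}\Bigr\rfloor\frac{(\lambda_E^+-\lambda_E^-)^2}{4\pi^2n^2}\int_M\omega_g^n ,
\end{equation}
where $\lambda_E^\pm$ are the normalized extremal slopes of $E$. For stable bundles the right side vanishes, and \eqref{WYY} is the Bogomolov--L\"ubke inequality. We ask how far this necessary condition is from being sufficient, and whether $\kappa_3,\dots,\kappa_n$ obey inequalities of the same kind.

On projective surfaces the answer is classical. For a given rank $r\geq2$ and algebraic $c_1$, stable bundles exist for all large $c_2$; see Taubes \cite{Tau84}, Gieseker \cite{Gie88} and Li--Qin \cite{LQ94}. In higher dimensions, Maruyama \cite[Appendix]{Mar78} constructed stable bundles of rank $r\geq n$ with given $c_1$ and with $c_2$ of arbitrarily large degree, but without prescribing the Chern classes. For Calabi--Yau threefolds, Douglas, Reinbacher and Yau \cite{DRY06} conjectured a sufficient condition on $(c_1,c_2,c_3)$. It has been studied on special threefolds, for example elliptic ones \cite{AC14}.

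From now on $M$ is a projective manifold of dimension $n\geq2$, and stability refers to an arbitrary K\"ahler or Gauduchon metric $\omega_g$. Fix a norm on $H^*(M,\R)$ and a very ample line bundle $H$. Let $K_{\rm alg}(M)$ be the subgroup of the topological $K$-group $K(M)$ generated by holomorphic bundles. We call a smooth complex vector bundle $V$ \emph{$K$-algebraic} if $[V]\in K_{\rm alg}(M)$. This is necessary for $V$ to have a holomorphic structure. It is automatic on $\P^n$ and on simply connected Calabi--Yau threefolds.

Let $D^j\subset H^{2j}(M,\R)$ be the span of the products of $j$ divisor classes. Let $\mathcal C\subset D^2$ be the cone of nonempty finite sums of products of two real ample classes. Let $p$ be the least number of ample classes whose $j$-th powers span $D^j$ for all $j\geq3$, and put
\begin{equation}
r_0=n+(n-2)\min\{p,n\}.
\end{equation}
Thus $r_0\leq n(n-1)$, and $r_0=2n-2$ if $n\leq3$ or if $M$ has Picard number one. Here is our main result.

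\begin{thm}\label{main}
For every $\gamma\in\mathcal C$ there is $\eps=\eps(M,\omega_g,\gamma)>0$ with the following property. Let $V$ be a $K$-algebraic vector bundle of rank $r\geq r_0$. Suppose that, for some $d\geq r/\eps$ and all $3\leq j\leq n$,
\begin{equation}\label{region}
|\kappa_2(V)+d\gamma|\leq\eps d,\qquad |\kappa_j(V)|\leq\eps d^{\,j-1},\qquad \dist(\kappa_j(V),D^j)\leq\eps d .
\end{equation}
Then $V$ admits a stable holomorphic structure, and hence a Hermitian-Einstein metric.
\end{thm}

The last condition in \eqref{region} is empty when the rational algebraic classes of $M$ are generated by divisors. By the hard Lefschetz theorem it is also empty when $n\leq4$. A lower bound for $d$ which is linear in $r$ cannot be avoided: on $\P^2$, a stable bundle with $r\geq2$ and $c_1=0$ has $c_2\geq r$.

The range $d^{\,j-1}$ is much larger than the homogeneous range $d^{\,j/2}$. This rules out higher analogues of the Bogomolov--L\"ubke inequality. Write $k_j=\kappa_j\cdot H^{n-j}$.

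\begin{cor}\label{only}
Fix $r\geq r_0$. Let $P(x_2,\dots,x_n)$ be a continuous function which is homogeneous when $x_j$ has weight $j$. If $P(k_2(E),\dots,k_n(E))\geq0$ for all stable bundles $E$ of rank $r$, then $P\geq0$ on the whole half-space $\{x_2\leq0\}$.
\end{cor}

On threefolds we reach the smallest rank in which $c_3$ is a free parameter.

\begin{thm}\label{three}
Let $n=3$ and let $A,B$ be real ample classes. There is $\eps>0$ with the following property. Let $V$ be a smooth complex vector bundle of rank $r\geq3$ such that $c_1(V)$ and $c_2(V)$ are classes of integral algebraic cycles. If, for some $d\geq r/\eps$,
\begin{equation}
|\kappa_2(V)+dAB|\leq\eps d,\qquad |\kappa_3(V)|\leq\eps d^2,
\end{equation}
then $V$ admits a stable holomorphic structure.
\end{thm}

The exponent in $\eps d^2$ is optimal; see Proposition~\ref{sharp}. Now let $M$ be a simply connected Calabi--Yau threefold. Conjecture~1.1 of \cite{DRY06} concerns Chern classes with
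\begin{equation}\label{DRY}
-\frac{\kappa_2}{r}=D^2+\frac{c_2(M)}{24},\qquad \frac{|\kappa_3|}{r}<c\,D^3,
\end{equation}
where $D$ is an ample class and $c$ is an explicit constant. It predicts that they belong to a reflexive sheaf which is stable for some polarization. We obtain this for large $D$, with vector bundles, a prescribed polarization and any constant $c$.

\begin{cor}\label{DRYcor}
Let $M$ be a simply connected projective Calabi--Yau threefold, let $c>0$, and let $\mathcal K$ be a closed cone whose nonzero elements are real ample classes. There is $R>0$ such that every smooth complex vector bundle of rank $r\geq3$ which satisfies \eqref{DRY} with $D\in\mathcal K$ and $|D|\geq R$ admits a stable holomorphic structure.
\end{cor}

On a surface, Taubes' theorem says that a bundle becomes Hermitian-Einstein after enough charge has been added at points. In higher dimensions the charge is added in codimension two, and the statement holds in every rank $r\geq n$.

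\begin{thm}\label{graft}
Given $r\geq n$ and $c\in\NS(M)$, there is a coherent sheaf $Q$, supported in codimension two, such that the following are equivalent for every smooth complex vector bundle $V$ of rank $r$ with $c_1(V)=c$.
\begin{enumerate}
\item $V$ is $K$-algebraic.
\item For all large $k$, the rank $r$ bundle with class $[V]-k[Q]$ admits a stable holomorphic structure.
\end{enumerate}
\end{thm}

Finally, if unstable bundles are allowed, no size condition is needed.

\begin{thm}\label{alg}
A smooth complex vector bundle of rank $r\geq n+1$ on $M$ admits a holomorphic structure if and only if it is $K$-algebraic. In particular, every topological vector bundle of rank greater than $n$ on $\P^n$ is algebraic.
\end{thm}

Which topological bundles on a projective manifold are algebraic is an old question; see \cite[Chapter~I, \S6]{OSS80} for $\P^n$. It was treated by Schwarzenberger \cite{Sch61} on surfaces, by Atiyah--Rees \cite{AR76} on $\P^3$, and by B\u anic\u a--Putinar \cite{BP87} on threefolds. We are not aware of an earlier result like Theorem~\ref{alg} for $n\geq4$.

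Let us describe the proofs. Our bundles are elementary transformations
\[
0\longrightarrow E\longrightarrow F\longrightarrow U\longrightarrow0
\]
in the sense of Maruyama \cite{Mar73,Mar78}, where $F$ is a sum of line bundles and $U$ is supported on a divisor. The work lies in prescribing the class of $U$ exactly while keeping $r$ small. There are three ingredients.

First, we let a determinantal subvariety $Z$ of codimension two move in a one-parameter family. The divisor swept out carries sheaves of class $\lambda[\cO_Z]+\text{const}$, with $\lambda$ arbitrarily large. Any direct sum of such sheaves in general position is generated by $n$ sections. The classes $[\cO_Z]$ generate the algebraic classes of rank zero with $c_1=0$, and they satisfy a positive relation modulo divisor classes.

Second, a fixed number of further divisors, carrying bundles of rank $n-1$, produce values of $\kappa_j$ of size $d^{\,j-1}$ and of either sign.

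Third, stability is tested on curves, where $E$ is a general Hecke modification at $O(r)$ points. This gives the uniformity in $r$.

\begin{remark}
We say nothing about the conjecture of \cite{DRY06} for small $D$ or in rank two. We do not claim that the cone $\mathcal C$, the bound $r_0$ or the last condition in \eqref{region} is optimal. We do not know whether Theorem~\ref{alg} holds for $r=n\geq4$.
\end{remark}

\section{Elementary transformations}

We first fix some conventions. The group $\NS(M)$ is a subgroup of $H^2(M,\Z)$, torsion included. In cohomological formulas a line bundle stands for its first Chern class. We write $\mathcal F(m)=\mathcal F\ts H^m$, and $\mathcal F|_x$ is the fibre of $\mathcal F$ at $x$. Coherent sheaves have classes in $K_{\rm alg}(M)$, through locally free resolutions. Put
\[
t=[H],\qquad z=1-t^{-1},\qquad \Gamma=\{\xi\in K_{\rm alg}(M):\rk\xi=0,\ c_1(\xi)=0\}.
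\]
Then $z^{n+1}=0$, and $\Gamma$ is finitely generated. For $r\geq n$, every class of rank $r$ in $K(M)$ is the class of a smooth bundle, unique up to isomorphism \cite[Chapter~9]{Hus94}. So it is always enough to construct a holomorphic bundle with the right class in $K(M)$.

\begin{defn}
A torsion sheaf $U$ on $M$ is \emph{$r$-admissible} if it is globally generated, has projective dimension at most one, and
\[
\dim\{x\in M:\dim U|_x\geq\mu\}\leq r-\mu\qquad\text{for all }\mu\geq1 .
\]
A set of negative dimension is understood to be empty.
\end{defn}

\begin{lemma}\label{kernel}
Let $U$ be $r$-admissible, and let $F$ be a bundle of rank $r$ with $F^*$ globally generated. Then a general homomorphism $F\to U$ is surjective, and its kernel is locally free.
\end{lemma}

\begin{proof}
The map $\Hom(F,U)\to\Hom(F|_x,U|_x)$ is onto. If $\dim U|_x=\mu\geq1$, the homomorphisms which are not surjective at $x$ therefore have codimension $r-\mu+1$. This exceeds the dimension of the set of such $x$. The kernel of a surjection is locally free because $U$ has projective dimension at most one.
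\end{proof}

Let $W$ be a globally generated bundle of rank $w\geq2$, and set
\begin{equation}\label{bW}
b(W)=1-[W\ts(\det W)^{-1}]+(w-1)[(\det W)^{-1}]\in\Gamma .
\end{equation}
By the Hilbert--Burch theorem $b(W)=[\cO_Z]$, where $Z$ is the degeneracy scheme of $w-1$ general sections of $W$. For line bundles $A,B$ we have
\begin{equation}\label{bAB}
b(A\oplus B)=(1-[A^{-1}])(1-[B^{-1}]).
\end{equation}
Now choose a general homomorphism
\[
\phi:\cO^{\oplus(w-1)}\longrightarrow\mathcal W=W\boxtimes\cO_{\P^1}(n)
\]
on $M\times\P^1$. Let $\widetilde Y$ be the scheme defined by its maximal minors, let $\pi:M\times\P^1\to M$ be the projection, and put
\[
U_\lambda(W)=\pi_*\bigl(\cO_{\widetilde Y}\ts\cO_{\P^1}(\lambda)\bigr).
\]

\begin{lemma}\label{sweep}
\begin{enumerate}
\item Fix $x\in M$ and $1\leq\mu\leq n+1$. The set of all $\phi$ for which the fibre $\widetilde Y_x\subset\P^1$ contains a subscheme of length $\mu$ has codimension at least $\mu$.
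\item For general $\phi$ and all $\lambda\geq n$, the sheaf $U_\lambda(W)$ is $n$-admissible, and $\dim U_\lambda(W)|_x$ is the length of $\widetilde Y_x$.
\item We have $[U_\lambda(W)]=\lambda\,b(W)+b'(W)$, where $b'(W)$ is independent of $\lambda$ and $\phi$. Moreover $b'(H\oplus H)=2nz+(1-2n)z^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Among $w\times(w-1)$ matrices over $\C[s]/(s^\mu)$, let $c(\mu)$ be the codimension of those whose maximal minors vanish. Put $c(0)=0$. The constant term of such a matrix kills a line in $\C^{w-1}$. Fix this line, and take it to be the first axis. Then the first column is divisible by $s$, which imposes $w$ conditions. After dividing that column by $s$, the minors vanish modulo $s^{\mu-1}$, which imposes $c(\mu-1)$ more. The line moves in $\P^{w-2}$, so $c(\mu)\geq c(\mu-1)+2$. Hence $c(\mu)\geq2\mu$.

The matrix $\phi(x,\cdot)$ is an arbitrary matrix of binary forms of degree $n$. Its restriction to a given subscheme of length $\mu\leq n+1$ is therefore arbitrary. Containing that subscheme has codimension at least $2\mu$, and these subschemes form a family of dimension $\mu$.

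(2) By (1) and a dimension count, for general $\phi$ all fibres $\widetilde Y_x$ have length at most $n$, and those of length at least $\mu$ lie over a set of dimension at most $n-\mu$. So $\widetilde Y$ is finite over $M$ and has codimension two in $M\times\P^1$, or is empty. The Hilbert--Burch complex
\begin{equation}\label{HB}
0\to(\det\mathcal W^{*})^{\oplus(w-1)}\to\mathcal W\ts\det\mathcal W^{*}\to\cO\to\cO_{\widetilde Y}\to0
\end{equation}
is then exact, and $\widetilde Y$ is Cohen--Macaulay of dimension $n-1$. Hence $U_\lambda(W)$ has projective dimension at most one. Its fibre at $x$ is $H^0(\cO_{\widetilde Y_x}(\lambda))$, which is a quotient of $H^0(\P^1,\cO(\lambda))$.

(3) Pushing \eqref{HB} forward gives
\[
[U_\lambda(W)]=(\lambda+1)-(\lambda+1+n-nw)[W\ts(\det W)^{-1}]+(w-1)(\lambda+1-nw)[(\det W)^{-1}],
\]
and both assertions follow.
\end{proof}

We shall use three types of \emph{pieces}. Below, $Y$ is a smooth member of a very ample linear system and $L$ is a globally generated line bundle.
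\begin{enumerate}
\item[(a)] The sheaves $\cO_Y\ts L$.
\item[(b)] The sheaves $U_\lambda(W)\ts L$ with $\lambda\geq n$.
\item[(c)] Globally generated vector bundles of rank $n-1$ on $Y$.
\end{enumerate}
In a direct sum of pieces, the divisors $Y$ and the maps $\phi$ are always chosen generally and independently of each other.

\begin{lemma}\label{sum}
A finite direct sum of pieces, of which $q$ have type {\rm(c)}, is $r$-admissible for all $r\geq n+(n-2)\min\{q,n\}$.
\end{lemma}

\begin{proof}
Let $\mu'(x)$ be the number of divisors $Y$ through $x$ plus the sum of the lengths of the fibres $\widetilde Y_x$. Codimensions add for independent choices. So for fixed $x$ and $\mu\leq n+1$, the condition $\mu'(x)\geq\mu$ has codimension at least $\mu$, by Lemma~\ref{sweep}(1). For general choices this gives $\dim\{\mu'\geq\mu\}\leq n-\mu$. At most $\min\{q,n\}$ pieces of type (c) pass through one point. Thus the fibre of the sum at $x$ has dimension at most $\mu'(x)+(n-2)\min\{q,n\}$.
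\end{proof}

\section{A stability criterion}

We reduce stability to finitely many curves which depend only on $(M,\omega_g)$.

\begin{lemma}\label{test}
There are finitely many morphisms $\nu:C\to M$ from smooth curves of genus at least two, each birational onto its image, with the following property. If $\nu^*E$ is stable for each of them, then the bundle $E$ is stable.
\end{lemma}

\begin{proof}
The $\omega_g$-degree is a linear form on $\NS(M)_\R$ which is positive on nonzero pseudo-effective classes. By \cite[Theorem~2.2]{BDPP13}, the dual of the pseudo-effective cone is the closure of the convex cone generated by images of complete intersection curves of very ample divisors on smooth projective modifications of $M$. The degree is an interior point of this dual cone. It is therefore a positive combination of finitely many such curves. After passing to multiples of the divisors and choosing general members, these curves have genus at least two and map birationally to their images.

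Suppose that $\nu^*E$ is stable. By openness, the same holds for the general curve $C'$ in the family of $C$. Let $S\subset E$ be a saturated subsheaf with $0<\rk S<\rk E$. At the generic point of $C'$ it defines a subbundle $S'$ of the pull-back of $E$, and the pull-back of $\det S$ maps nontrivially to $\det S'$. Hence
\[
\frac{c_1(S)\cdot C}{\rk S}\leq\frac{\deg S'}{\rk S}<\frac{c_1(E)\cdot C}{\rk E}.
\]
Now take the positive combination of these inequalities.
\end{proof}

We call these curves the \emph{test curves}. The point of the next lemma is that the number of modifications is linear in $r$.

\begin{lemma}\label{hecke}
Let $C$ be a smooth curve of genus $g\geq2$, let $\Delta$ be an effective divisor, and let $\cO(-\Delta)^{\oplus r}\subset F'\subset\cO^{\oplus r}$. Let $\Sigma\subset C\setminus\Delta$ be a finite set with
\[
|\Sigma|\geq(r+1)(2g-1+\deg\Delta).
\]
For general hyperplanes $S_x\subset F'|_x$, $x\in\Sigma$, the kernel $E$ of $F'\to\bigoplus_x F'|_x/S_x$ is stable.
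\end{lemma}

\begin{proof}
These kernels form a family with fixed determinant over $(\P^{r-1})^\Sigma$. Stable bundles are dense in any versal family with fixed determinant. So it suffices to find one point at which the Kodaira--Spencer map
\[
\bigoplus_{x\in\Sigma}\Hom(S_x,F'|_x/S_x)\longrightarrow H^1(C,\End_0E)
\]
is onto. Choose $r+1$ hyperplanes of $\C^r$ in general position, and take each of them as $S_x$ for at least $2g-1+\deg\Delta$ points $x$.

Let $\psi\in H^0(\End_0E\ts K_C)$ annihilate the image under Serre duality. Near $x\in\Sigma$ take a coordinate $s$ and a frame $e_1,\dots,e_r$ of $F'$ such that $E$ is spanned by $e_1,\dots,e_{r-1},se_r$. As an endomorphism of $F'$, the only possible polar part of $\psi$ is $e_r\mapsto\sum_{i<r}v_ie_i\,ds/s$. The deformation $e_i\mapsto e_i+\epsilon u_ie_r$ pairs with $\psi$ to give the residue $\pm\sum u_iv_i$. Hence all $v_i$ vanish. Thus $\psi$ is regular on $F'$ and preserves every $S_x$.

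Now $\psi$ is a matrix with entries in $H^0(K_C(\Delta))$, and $\deg K_C(\Delta)=2g-2+\deg\Delta$. So $\psi$ preserves each of the $r+1$ constant hyperplanes identically. It is then a scalar, and since it is trace-free, it is zero.
\end{proof}

Choose very ample line bundles $H_1,\dots,H_\rho$ which generate $\NS(M)$. Let $\mathcal N$ be the finite set of line bundles $\bigotimes H_i^{e_i}$ with $e_i\in\{0,1\}$. Call a bundle $F$ \emph{standard} if $F^*$ is a direct sum of members of $\mathcal N$. Note that
\begin{equation}\label{standard}
\text{every element of $\NS(M)/r\NS(M)$ is $c_1$ of a standard bundle of rank $r$.}
\end{equation}
On each test curve choose a nonzero section of each $\nu^*N$, $N\in\mathcal N$, and let $\Delta_0$ be the sum of their divisors. Then $\cO(-\Delta_0)^{\oplus r}\subset\nu^*F\subset\cO^{\oplus r}$ for every standard $F$ of rank $r$.

\begin{prop}\label{stable}
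Let $F$ be standard of rank $r$, and let $U=U'\oplus U''$ be $r$-admissible. Suppose that for each test curve $\nu:C\to M$, of genus $g$, the following hold.
\begin{enumerate}
\item $\nu(C)\not\subset\supp U$, and $\nu^*U''\cong\cO_\Sigma$ for a reduced divisor $\Sigma$ disjoint from $\Delta_0$ and from $\supp\nu^*U'$.
\item The restriction $H^0(M,U'')\to H^0(\cO_\Sigma)$ is onto.
\item $|\Sigma|\geq(r+1)\bigl(2g-1+\deg\Delta_0+c_1(U')\cdot C\bigr)$.
\end{enumerate}
Then the kernel $E$ of a general map $F\to U$ is a stable bundle of class $[F]-[U]$.
\end{prop}

\begin{proof}
By Lemma~\ref{kernel}, $E$ is a bundle of this class. Since $\nu(C)\not\subset\supp U$, the sequence $0\to\nu^*E\to\nu^*F\to\nu^*U\to0$ is exact. The sheaf $\nu^*U'$ has length $c_1(U')\cdot C$, so it is killed by an effective divisor $\Delta'$ of that degree with the same support. Thus $F'=\ker(\nu^*F\to\nu^*U')$ satisfies the hypothesis of Lemma~\ref{hecke} with $\Delta=\Delta_0+\Delta'$. By (2) and the global generation of $F^*$, a general map $F\to U''$ induces general hyperplanes at the points of $\Sigma$. So $\nu^*E$ is stable, and Lemma~\ref{test} applies.
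\end{proof}

\begin{cor}\label{stabilizer}
Fix $c'\in\NS(M)$. There are integers $a,m>0$, independent of $r$, with the following property. Let $U'$ be a sum of pieces with $c_1(U')=c'$, of which $q$ have type {\rm(c)}. Let $F$ be standard of rank $r\geq n+(n-2)\min\{q,n\}$. Then
\[
[F]-[U']-(r+1)[\cO_Y(m)],\qquad Y\in|H^a|,
\]
is the class of a stable bundle.
\end{cor}

\begin{proof}
Choose $a$ and $m$ such that $m\geq aH\cdot C\geq2g-1+\deg\Delta_0+c'\cdot C$ for all test curves. Put $U''=\bigoplus_{j=0}^r\cO_{Y_j}(m)$ with general $Y_j\in|H^a|$. Each $Y_j$ meets $\nu(C)$ transversally in $aH\cdot C$ smooth points, and sections of $H^m$ take arbitrary values at these points. Apply Lemma~\ref{sum} and Proposition~\ref{stable}.
\end{proof}

\section{Generators of $\Gamma$ and proof of Theorem \ref{graft}}

The integers $\lambda$ in Lemma~\ref{sweep} must be positive. So, besides generators of $\Gamma$, we need a positive relation among them. Let $\mathfrak a\subset\Gamma$ be the image of $z^2\,\Z[t^{\pm1}]$.

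\begin{lemma}\label{generators}
There are globally generated bundles $W_1,\dots,W_l$ such that the classes $b(W_i)$ generate $\Gamma$ and $\sum_ib(W_i)\in\mathfrak a$.
\end{lemma}

\begin{proof}
Call two globally generated bundles $W,W'$ of rank at least two \emph{partners} if $b(W)+b(W')\in\mathfrak a$. Let $\Gamma'$ be the group generated by the classes $b(W)$ of all $W$ which have a partner. It suffices to prove $\Gamma'=\Gamma$, for then we can take finitely many generators together with their partners.

Let $G$ be globally generated with $\det G\cong H^q$. Embed $G$ as a subbundle of $(H^m)^{\oplus N}$, with $m>0$ and $N>\rk G$. The quotient $G'$ is globally generated, with determinant $H^{q'}$ where $q+q'=Nm$. For large $k$ put $W=G\oplus H^{k-q}$ and $W'=G'\oplus H^{k-q'}$. By \eqref{bW},
\[
b(W)+b(W')=2-t^{-q}-t^{-q'}-Nt^{m-k}+Nt^{-k}.
\]
This Laurent polynomial vanishes to second order at $t=1$, so $W$ and $W'$ are partners. Therefore
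\[
f_G(k):=1-t^{-q}-t^{-k}\bigl([G]-\rk G\bigr)=b(W)
\]
lies in $\Gamma'$ for all large $k$. Since $z^{n+1}=0$, the $(n+1)$-st difference of $f_G$ in $k$ is zero. Descending induction gives $f_G(0)\in\Gamma'$.

The same difference argument, applied to $k\mapsto[E(k)]$, shows that globally generated bundles generate $K_{\rm alg}(M)$. So any $\xi\in\Gamma$ can be written as $[G_1]-[G_2]$, with $G_1,G_2$ globally generated of equal rank and equal $c_1$. Add the line bundle $H^q\ts(\det G_i)^{-1}$ to $G_i$, for a large $q$. These two line bundles are topologically isomorphic, so $\xi$ is unchanged, and now both determinants equal $H^q$. Then $\xi=f_{G_2}(0)-f_{G_1}(0)\in\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graft}]
Clearly (2) implies (1), whatever $Q$ is. Take $W_i$ as in Lemma~\ref{generators}, and apply Corollary~\ref{stabilizer} with $c'=\sum c_1(b'(W_i))$ and $q=0$. By \eqref{standard}, there are a standard bundle $F$ and a line bundle $L$, depending only on $r$ and $c$, such that
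\[
\xi=[F]-[V\ts L]-\sum_ib'(W_i)-(r+1)[\cO_Y(m)]
\]
has $c_1(\xi)=0$. Write $b(W_i)=[\cO_{Z_i}]$ and put $Q=\bigoplus_i\cO_{Z_i}\ts L^{-1}$.

If $V$ is $K$-algebraic, then $\xi=\sum m_ib(W_i)$ with $m_i\in\Z$. For large $k$ take $U'=\bigoplus_iU_{m_i+k}(W_i)$. Corollary~\ref{stabilizer} gives a stable bundle of class $[V\ts L]-k\sum b(W_i)$. Twist it by $L^{-1}$.
\end{proof}

We shall also need a quantitative version of Lemma~\ref{generators}. Put $\cD=\bigoplus_{j\geq3}D^j$.

\begin{lemma}\label{semigroup}
For each $\gamma\in\mathcal C$ there are globally generated bundles $W_1,\dots,W_l$, a class $\zeta\in\gamma+\cD$ and a number $\eta>0$ with the following property. If $\xi\in\Gamma$ and $d\geq1/\eta$ satisfy $|\ch(\xi)-d\zeta|\leq\eta d$, then
\[
\xi=\sum_i\lambda_ib(W_i)\qquad\text{with integers }\lambda_i\geq n.
\]
\end{lemma}

\begin{proof}
Start with the bundles of Lemma~\ref{generators}. Then $\sum\ch b(W_i)\in cH^2+\cD$ for some $c\in\R$. For small $\tau>0$ the class $\gamma-\tau cH^2$ is still in $\mathcal C$, because
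\[
AB-s^2H^2=(A-sH)B+sH(B-sH).
\]
Write it as a positive combination of products $A'B'$ of very ample line bundles, and add the bundles $A'\oplus B'$ to the list. By \eqref{bAB} we obtain numbers $\tau_i>0$ with $\zeta:=\sum\tau_i\ch b(W_i)\in\gamma+\cD$.

The Chern character of $\xi-\sum\lfloor d\tau_i\rfloor b(W_i)$ has norm $O(\eta d+1)$. The map $\ch$ sends $\Gamma$ onto a discrete group and has finite kernel. So this class equals $\sum m_ib(W_i)$ with $m_i=O(\eta d+1)$, where the implied constants do not depend on $\eta$. For small $\eta$ we get $\lfloor d\tau_i\rfloor+m_i\geq n$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{only}}

The pieces of type (c) are supplied by the following lemma.

\begin{lemma}\label{large}
Let $A$ be a very ample line bundle. There is $C>0$ such that, for all real $u_2,\dots,u_n$, there is a globally generated bundle $G$ with $\ch(G)=\rk G+\sum_{j\geq1}u_j'A^j$, where
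\[
|u_j'-u_j|\leq C\quad(j\geq2),\qquad 0\leq u_1'\leq C\sum_{j\geq2}|u_j|^{1/j}.
\]
\end{lemma}

\begin{proof}
We work first on $\P^n$, with hyperplane class $x$. The bundles $S_q=\Omega^q(q+1)$, $0\leq q\leq n$, are globally generated, and $S_n=\cO$. By Bott's formula,
\[
\chi\bigl(S_i(-q-1)\bigr)=(-1)^q\delta_{iq},\qquad0\leq i,q\leq n.
\]
So the classes $\ch(S_q)$ form a basis of $H^*(\P^n,\Q)$. The coefficient of $\ch(S_q)$ in a class $\alpha$ is $(-1)^q\int\alpha\,e^{-(q+1)x}\operatorname{td}(\P^n)$. For $\alpha=x$ this equals $(-1)^qP'(-q-1)$, where $P(s)=(s+1)\cdots(s+n)/n!$. It is strictly positive for $0\leq q\leq n-1$.

These coefficients stay positive for $\alpha=x\pm\delta x^j$, if $\delta>0$ is small and rational. Clearing denominators, we find an integer $N>0$ and globally generated bundles $G_j^\pm$, $2\leq j\leq n$, with
\[
\ch(G_j^\pm)=\rk G_j^\pm+Nx\pm N\delta x^j .
\]

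For each $k\geq1$ choose a morphism $f_k:M\to\P^n$ with $f_k^*\cO(1)=A^k$. By the Hilbert--Waring theorem, $\lfloor|u_j|/N\delta\rfloor$ is a sum of a bounded number of powers $k^j$. Let $G$ be the direct sum, over all $j$ and all these $k$, of the bundles $f_k^*G_j^\pm$, the sign being that of $u_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We make the following choices independently of $V$ and $r$. Take $W_i,\zeta,\eta$ from Lemma~\ref{semigroup}. Take very ample line bundles $A_1,\dots,A_p$ whose $j$-th powers span $D^j$ for $j\geq3$. Take $a,m$ from Corollary~\ref{stabilizer} for
\[
c'=\sum_ic_1(b'(W_i))+(n-1)\sum_kA_k .
\]
All implied constants below depend only on these choices.

By \eqref{standard}, after twisting $V$ by a line bundle, there is a standard bundle $F$ of rank $r$ such that
\[
c_1(V)=c_1(F)-c'-(r+1)aH .
\]
In particular $\beta=c_1(V)/r$ is bounded. By \eqref{region} we can write
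\[
r-\kappa(V)=d\gamma+\theta+O(\eps d),\qquad\theta\in\cD,\quad|\theta_j|=O(\eps d^{\,j-1}).
\]
Put $\xi_0=[F]-[V]-\sum_ib'(W_i)-(r+1)[\cO_Y(m)]$. Since $\ch(V)=e^\beta\kappa(V)$ and $r\leq\eps d$, we have
\begin{equation}\label{xi0}
\ch(\xi_0)=d\zeta+\sigma+O(\eps d),\qquad\sigma:=e^\beta(d\gamma+\theta)-d\zeta .
\end{equation}
Here $\sigma\in\cD$. As $d\leq\eps d^2$, we also have $|\sigma_j|=O(\eps d^{\,j-1})$ for $j\geq3$. Expand $\sigma_j$ in the classes $A_k^j$, and divide the resulting polynomial in $A_k$ by the power series $1-e^{-A_k}$. This gives
\[
\sigma=\sum_{k=1}^p(1-e^{-A_k})\sum_{j=2}^{n-1}u_{kj}A_k^j,\qquad u_{kj}=O(\eps d^{\,j}).
\]

Apply Lemma~\ref{large} to $A_k$ and the numbers $u_{kj}$, with $u_{kn}=0$, and restrict the bundle to a general $Y_k\in|A_k|$. A globally generated bundle on $Y_k$ of rank greater than $n-1$ has a nowhere vanishing section. After dividing by trivial subbundles or adding trivial summands, we therefore obtain a piece $G_k$ of type (c). As a sheaf on $M$ it satisfies
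\[
\ch(G_k)=(1-e^{-A_k})\Bigl(n-1+u'_{k1}A_k+\sum_{j=2}^{n-1}\bigl(u_{kj}+O(1)\bigr)A_k^j\Bigr),\qquad u'_{k1}=O(\eps^{1/n}d).
\]
Hence $\sum_k\ch(G_k)=\sigma+O(\eps^{1/n}d)$.

The class $\xi=\xi_0-\sum_k[G_k]$ lies in $\Gamma$, and \eqref{xi0} gives $\ch(\xi)=d\zeta+O(\eps^{1/n}d)$. For small $\eps$, Lemma~\ref{semigroup} yields $\xi=\sum\lambda_ib(W_i)$ with $\lambda_i\geq n$. Put
\[
U'=\bigoplus_iU_{\lambda_i}(W_i)\oplus\bigoplus_kG_k .
\]
Then $c_1(U')=c'$ and $[V]=[F]-[U']-(r+1)[\cO_Y(m)]$. Since $r\geq r_0$, Corollary~\ref{stabilizer} shows that this is the class of a stable bundle. The metric is given by Theorem~A.
\end{proof}

\begin{proof}[Proof of Corollary \ref{only}]
Let $x_2<0$, and let $x_3,\dots,x_n$ be arbitrary. The class $\ch(z^j)$ is a polynomial in $H$ with lowest term $H^j$. So for each $s>0$ there are integers $m_j$ such that the bundle $V_s$ of class $r+\sum_{j\geq2}m_jz^j$ has $k_j(V_s)=s^jx_j+O(1)$, and $\kappa_j(V_s)\in\R H^j$. Take $\gamma=H^2$ and $d=-k_2(V_s)/H^n$, which is comparable to $s^2$. Since $j<2(j-1)$ for $j\geq3$, Theorem~\ref{main} applies when $s$ is large. By homogeneity and continuity, $P(x_2,\dots,x_n)\geq0$. The case $x_2=0$ follows by continuity.
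\end{proof}

\section{Threefolds and proofs of Theorem \ref{three} and Corollary \ref{DRYcor}}

In this section $n=3$, and we identify $H^6(M,\R)$ with $\R$.

\begin{proof}[Proof of Theorem \ref{three}]
We first check that $V$ is $K$-algebraic. Subtracting classes of line bundles and of structure sheaves of curves from $[V]$, we reach a class with $\rk=c_1=c_2=0$. Its classifying map lifts to the $5$-connected cover of $BU$. So it comes from the top cell of $M$, and is a multiple of the class of a point.

Here $r_0=4$, so Theorem~\ref{main} covers $r\geq4$. Let $r=3$. Replacing $V$ by $V^*$ if necessary, we may assume that $\kappa_3\leq0$.

Choose rational ample classes $A',B'$ close to $A,B$ such that $A-A'$ and $B-B'$ are ample. Then $\gamma'=AB-A'B'$ lies in $\mathcal C$, and we may assume that
\begin{equation}\label{delta}
\delta:=(A'+B')\cdot\Bigl(\frac{A'B'}{6}-\frac{\gamma'}{3}\Bigr)>0 .
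\end{equation}
Apply Lemma~\ref{semigroup} to $\gamma'$, obtaining $W_i$, $\zeta=\gamma'+\zeta_3$ and $\eta$. We shall take
\[
U'=\cO_{Y}(k)\oplus\bigoplus_iU_{\lambda_i}(W_i),\qquad Y\in|H|,\quad k\geq0.
\]
Its first Chern class is independent of $k$ and of the $\lambda_i$.

\emph{The sheaf $U''$.} Let $a$ be large and divisible, and let $W$ be the sum of two very ample line bundles with classes $aA'$ and $aB'$. Define $U''$ like $U_\lambda(W)$, but with $\cO_{\P^1}(1)$ in place of $\cO_{\P^1}(n)$. Thus $\phi$ is a general $2\times2$ matrix of sections on $M$. It vanishes nowhere, as $\dim M=3$. So $\widetilde Y$ maps isomorphically onto the divisor $\{\det\phi=0\}$, and $U''$ is the pull-back of $\cO_{\P^1}(\lambda)$ to this divisor. The proofs of Lemmas~\ref{sweep} and~\ref{sum} show that $U'\oplus U''$ is $3$-admissible, and that $[U'']-\lambda b(W)$ is independent of $\lambda$. Also $c_1(U'')=a(A'+B')$.

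We check the hypotheses of Proposition~\ref{stable}. Condition (1) is open and holds for general diagonal matrices. Condition (3) holds when $a$ is large. For distinct points $x,x'\in\nu(C)$ and $s\in\P^1$, the equations $\phi(x,s)=\phi(x',s)=0$ impose four conditions on $\phi$, while $(x,x',s)$ has three parameters. So the points of $\Sigma$ have distinct images in $\P^1$, and (2) holds when $\lambda\geq|\Sigma|$.

\emph{The class.} Twist $V$ so that $c_1(V)=c_1(F)-c_1(U')-c_1(U'')$ for a standard bundle $F$ of rank three. Then
\[
\beta:=\frac{c_1(V)}3=-\frac a3(A'+B')+\beta_0,
\]
where $\beta_0$ lies in a finite set independent of $a$. Fix $a$ so large that, in addition, $a\delta+\beta_0AB-\zeta_3>0$ for all these $\beta_0$. From here on, constants may depend on $a$.

Put $\lambda=\lfloor d/a^2\rfloor$, which exceeds $|\Sigma|$ when $\eps$ is small, and
\[
\xi=[F]-[V]-[U'']-[\cO_Y(k)]-\sum_ib'(W_i)\in\Gamma .
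\]
By \eqref{bAB}, $\ch(U'')=dA'B'\bigl(1-\frac a2(A'+B')\bigr)+O(1)$. Using $\ch(V)=e^\beta\kappa(V)$ and \eqref{delta}, we find
\[
\ch(\xi)=d\zeta+\Bigl(T-\frac{k^2H^3}2\Bigr)+O(\eps d+k),\qquad T:=-\kappa_3+d\,(a\delta+\beta_0AB-\zeta_3).
\]
We have $0\leq T=O(\eps d^2)$. Take $k=\lfloor(2T/H^3)^{1/2}\rfloor=O(\eps^{1/2}d)$. Then $\ch(\xi)=d\zeta+O(\eps^{1/2}d)$. For small $\eps$, Lemma~\ref{semigroup} provides integers $\lambda_i\geq3$ with $\xi=\sum\lambda_ib(W_i)$. Thus $[V]=[F]-[U']-[U'']$, and Proposition~\ref{stable} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{DRYcor}]
Since $H^2(M,\cO_M)=0$, every class in $H^2(M,\Z)$ is algebraic. So is every class in $H^4(M,\Z)$, by Voisin's proof of the integral Hodge conjecture for Calabi--Yau threefolds \cite{Voi06}.

If $\eps$ works in Theorem~\ref{three} for the class $AB$, then $\eps/2$ works for all classes within $\eps/2$ of it. By compactness, a single $\eps$ works for all $A=B\in\mathcal K$ of norm one. Take $A=B=D/|D|$ and $d=r|D|^2$. Then \eqref{DRY} gives
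\[
|\kappa_2+dAB|=O(r)=O(d/|D|^2),\qquad|\kappa_3|=O(r|D|^3)=O(d^2/|D|).
\]
So Theorem~\ref{three} applies once $|D|$ is large, independently of $r$.
\end{proof}

For completeness we show that the quadratic range cannot be enlarged. The argument is Mumford's \cite[Lecture~14]{Mum66}.

\begin{prop}\label{sharp}
There is $C=C(M,H,r)$ such that every $H$-semistable bundle $E$ of rank $r$ on the threefold $M$ satisfies
\[
|\kappa_3(E)|\leq\tfrac12\bigl(\kappa_2(E)\cdot H\bigr)^2+C\bigl(|\kappa_2(E)|+1\bigr).
\]
\end{prop}

\begin{proof}
Twist $E$ so that $c_1(E)$ is bounded, and put $d=-\kappa_2\cdot H\geq0$. Let $S\in|H|$ be general, and let $X\subset S$ be a general hyperplane section. By the Grauert--M\"ulich theorem \cite[Theorem~3.1.2]{HL10}, the Harder--Narasimhan slopes of $E|_X$ are bounded. So there is $m=m(M,H,r)$ such that $E|_X$ is $m$-regular and $H^0(E|_X(-m))=0$.

The restriction sequences now bound $h^0(E|_S(m))$ and $h^0(E(m))$, and give $H^2(E|_S(m))=0$. By Riemann--Roch, $h^1(E|_S(m))=d+O(1)$. Since $E|_X$ is $m$-regular, $h^1(E|_S(k))$ decreases strictly for $k\geq m$ until it vanishes. Hence
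\[
h^2(E(m))\leq\sum_{k>m}h^1(E|_S(k))\leq\tfrac12d^2+O(d+1).
\]
As $\kappa_3=\chi(E(m))+O(|\kappa_2|+1)$, this bounds $\kappa_3$ from above. Apply the same argument to $E^*$.
\end{proof}

\section{Proof of Theorem \ref{alg}}

Let $V$ be $K$-algebraic. Splitting off trivial summands, we may assume that $r=n+1$. We shall find
\[
V\cong H^m\oplus E,\qquad E=\ker\bigl((H^{-a})^{\oplus n}\to U\bigr),
\]
with $a$ large and $m$ close to $na$. The large summand $H^m$ forces $E$ to have a large discriminant, and this leaves room for positive multiplicities in $U$. These multiplicities come from the following arithmetic lemma, in which $t$ is an indeterminate, $z=1-t^{-1}$ and $b'=2nz+(1-2n)z^2$.

\begin{lemma}\label{arith}
Let $R\in\Z[t^{\pm1}]$ with $R(1)=0$. There are integers $a>0$ and $m$, and finitely many pairs of integers $s_\alpha\geq-a$, $\lambda_\alpha\geq n$, such that
\begin{equation}\label{congruence}
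t^m+nt^{-a}-(n+1)-R\equiv\sum_\alpha(\lambda_\alpha z^2+b')\,t^{s_\alpha}\pmod{z^{n+1}}.
\end{equation}
\end{lemma}

\begin{proof}
The class of a real Laurent polynomial $\sum y_st^s$ modulo $z^{n-1}$ determines, and is determined by, its moments $\sum y_ss^j$, $0\leq j\leq n-2$.

\emph{The exponents.} Let $\rho$ be the function on $[-1,n]$ equal to $n(1+\tau)$ for $\tau\leq0$ and to $n-\tau$ for $\tau\geq0$. Put $v(\tau)=(1,\tau,\dots,\tau^{n-2})$ and $v_\rho=\int v\rho\,d\tau$. A nonzero polynomial which is nonnegative on $[-1,n]$ has positive integral against $\rho$. So $v_\rho$ is an interior point of the convex cone generated by the vectors $v(\tau)$. Choose a finite set $\Theta\subset(-1,n)$ of dyadic rationals such that $v_\rho$ is interior to the cone generated by $v(\Theta)$.

Let $a=2^k$ with $k$ large, and put
\[
T_k=a\Theta\subset\Z,\qquad T_i=\{2^ij:0\leq j\leq n-2\}\quad(0\leq i<k).
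\]
The exponents $s_\alpha$ run through the disjoint union of $T_0,\dots,T_k$. Their number $N$ is $O(k)$. Put $m=na+R'(1)+2nN$. Then
\[
t^m+nt^{-a}-(n+1)-R-b'\sum_\alpha t^{s_\alpha}=z^2P
\]
for some $P\in\Z[t^{\pm1}]$, because the left side vanishes to second order at $t=1$. We must solve $\sum\lambda_\alpha t^{s_\alpha}\equiv P$ modulo $z^{n-1}$.

\emph{A real solution.} The coefficient of $t^s$ in $\bigl(t^{na}+nt^{-a}-(n+1)\bigr)/z^2$ is $a\rho(s/a)+O(1)$. The rest of $z^2P$ is $z$ times a Laurent polynomial whose exponents are $O(a)$ and whose coefficients have total absolute value $O(k)$. It contributes $O(k)$ to each of $O(a)$ coefficients of $P$.

Fix an integer $K$, to be chosen below, and write
\[
P-K\sum_{i<k}\sum_{s\in T_i}t^s=\sum_s\rho_st^s .
\]
By the preceding estimates, $a^{-2}\sum_s\rho_s\,v(s/a)\to v_\rho$ as $k\to\infty$. Hence for large $k$,
\[
\sum_s\rho_st^s\equiv\sum_{s\in T_k}y_{k,s}t^s\pmod{z^{n-1}},
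\]
with real coefficients $y_{k,s}\geq ca^2$ for a constant $c>0$.

\emph{Rounding.} Suppose that the numbers $y_{i,s}$, $s\in T_i$, have been defined. Let $R_i=\sum_{s\in T_i}\{y_{i,s}\}t^s$, where braces denote fractional parts. If $i>0$, define the next numbers by
\[
R_i\equiv\sum_{s\in T_{i-1}}y_{i-1,s}t^s\pmod{z^{n-1}}.
\]
The exponents of $R_i$ have absolute value at most $2n\cdot2^{i-1}$. Lagrange interpolation at the nodes $T_{i-1}$ therefore gives $|y_{i-1,s}|\leq C$, where $C$ depends only on $n$ and $\Theta$.

Take $K\geq C+n+1$. Give the exponent $s\in T_k$ the multiplicity $\lfloor y_{k,s}\rfloor$, and give $s\in T_i$, $i<k$, the multiplicity $K+\lfloor y_{i,s}\rfloor$. For large $k$ all these multiplicities $\lambda_\alpha$ are at least $n$, and
\[
P-\sum_\alpha\lambda_\alpha t^{s_\alpha}\equiv R_0\pmod{z^{n-1}}.
\]
The left side has integer coefficients, and $1,t,\dots,t^{n-2}$ is a $\Z$-basis of $\Z[t^{\pm1}]/(z^{n-1})$. So the coefficients of $R_0$ are integers in $[0,1)$, and $R_0=0$.
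\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Only sufficiency needs proof, and we keep $r=n+1$. Take $W_i$ as in Lemma~\ref{generators}. For a large integer $q$, the class $qH-c_1(V)-\sum c_1(b'(W_i))$ is that of a very ample divisor $Y$. Then
\[
\xi=n+1+qz-[V]-[\cO_Y]-\sum_ib'(W_i)\in\Gamma .
\]
The classes $b(W_i)$ generate $\Gamma$ and their sum lies in $\mathfrak a$. So there are integers $\mu_i\geq n$ with $\xi-\sum\mu_ib(W_i)\in\mathfrak a$. For $U_1=\cO_Y\oplus\bigoplus_iU_{\mu_i}(W_i)$ this means that
\[
[V]+[U_1]=n+1+R(t)
\]
for some $R\in\Z[t^{\pm1}]$ with $R(1)=0$.

Apply Lemma~\ref{arith} to $R$, and put $U_2=\bigoplus_\alpha U_{\lambda_\alpha}(H\oplus H)\ts H^{s_\alpha}$. By \eqref{bAB} and Lemma~\ref{sweep}(3), $[U_2]$ is the right side of \eqref{congruence}. Therefore
\[
[V]=t^m+nt^{-a}-[U_1\oplus U_2].
\]
Since $s_\alpha+a\geq0$, the sheaf $(U_1\oplus U_2)\ts H^a$ is a sum of pieces of types (a) and (b). It is $n$-admissible by Lemma~\ref{sum}. By Lemma~\ref{kernel}, a general map $(H^{-a})^{\oplus n}\to U_1\oplus U_2$ is onto and has a locally free kernel $E$. The holomorphic bundle $H^m\oplus E$ has class $[V]$, so it is smoothly isomorphic to $V$. The last assertion of the theorem follows because $K(\P^n)$ is generated by line bundles.
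\end{proof}

\begin{thebibliography}{BDPP13}

\bibitem[AC14]{AC14} B. Andreas and G. Curio, On the existence of stable bundles with prescribed Chern classes on Calabi-Yau threefolds, \emph{J. Geom. Phys.} 76 (2014).

\bibitem[AR76]{AR76} M. F. Atiyah and E. Rees, Vector bundles on projective 3-space, \emph{Invent. Math.} 35 (1976).

\bibitem[BP87]{BP87} C. B\u anic\u a and M. Putinar, On complex vector bundles on projective threefolds, \emph{Invent. Math.} 88 (1987).

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).

\bibitem[Don85]{Don85} S. K. Donaldson, Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles, \emph{Proc. London Math. Soc.} 50 (1985).

\bibitem[Don87]{Don87} S. K. Donaldson, Infinite determinants, stable bundles and curvature, \emph{Duke Math. J.} 54 (1987).

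\bibitem[DRY06]{DRY06} M. R. Douglas, R. Reinbacher and S.-T. Yau, Branes, bundles and attractors: Bogomolov and beyond, arXiv:math/0604597.

\bibitem[Gie88]{Gie88} D. Gieseker, A construction of stable bundles on an algebraic surface, \emph{J. Differential Geom.} 27 (1988).

\bibitem[Hus94]{Hus94} D. Husemoller, \emph{Fibre bundles}, third edition, Springer, 1994.

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[LY86]{LY86} J. Li and S.-T. Yau, Hermitian-Yang-Mills connection on non-K\"ahler manifolds, in \emph{Mathematical aspects of string theory} (San Diego, 1986), World Scientific.

\bibitem[LQ94]{LQ94} W.-P. Li and Z. Qin, Stable vector bundles on algebraic surfaces, \emph{Trans. Amer. Math. Soc.} 345 (1994).

\bibitem[Mar73]{Mar73} M. Maruyama, On a family of algebraic vector bundles, in \emph{Number theory, algebraic geometry and commutative algebra, in honor of Y. Akizuki}, Kinokuniya, 1973.

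\bibitem[Mar78]{Mar78} M. Maruyama, Moduli of stable sheaves II, \emph{J. Math. Kyoto Univ.} 18 (1978).

\bibitem[Mum66]{Mum66} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton University Press, 1966.

\bibitem[OSS80]{OSS80} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.

\bibitem[Sch61]{Sch61} R. L. E. Schwarzenberger, Vector bundles on algebraic surfaces, \emph{Proc. London Math. Soc.} 11 (1961).

\bibitem[Tau84]{Tau84} C. H. Taubes, Self-dual connections on 4-manifolds with indefinite intersection matrix, \emph{J. Differential Geom.} 19 (1984).

\bibitem[UY86]{UY86} K. Uhlenbeck and S.-T. Yau, On the existence of Hermitian-Yang-Mills connections in stable vector bundles, \emph{Comm. Pure Appl. Math.} 39 (1986).

\bibitem[Voi06]{Voi06} C. Voisin, On integral Hodge classes on uniruled or Calabi-Yau threefolds, in \emph{Moduli spaces and arithmetic geometry}, Adv. Stud. Pure Math. 45 (2006).

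\bibitem[WYY26]{WYY26} M. Wang, X. Yang and S.-T. Yau, Existence of twisted Hermitian-Einstein metrics on unstable vector bundles, arXiv:2606.15102.

\end{thebibliography}

\end{document}
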